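\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,fullpage}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cF}{\mathscr F}
\newcommand{\cD}{\mathscr D}
\newcommand{\cA}{\mathscr A}
\newcommand{\cR}{\mathscr R}
\newcommand{\cS}{\mathscr S}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\Bs}{\mathbf B}
\newcommand{\II}{\mathrm{II}}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Exc}{Exc}

\begin{document}
\title{Non-arithmetic flips of the moduli spaces of $K3$ surfaces}
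\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hassett--Keel--Looijenga program expects the birational models of the moduli space of polarized $K3$ surfaces to arise from the Baily--Borel compactification by flipping or contracting Shimura subvarieties. This is what happens in degrees $2$ and $4$. We prove that it is false in degree $6$ and in every degree at least $10$: the log minimal model program has flips whose centers are not Shimura subvarieties, and the number of these centers tends to infinity with the degree. In degree $6$ the same holds for every positive weighting of the unigonal, hyperelliptic and trigonal divisors. The new centers come from Arnold's bimodal singularities $E_{18}$, $E_{19}$ and $W_{17}$.
\end{abstract}
\maketitle

\section*{Introduction}

Let $\cF_{2d}$ be the moduli space of quasi-polarized complex $K3$ surfaces of degree $2d$, and let $\lambda$ be its Hodge class. Building on work of Looijenga \cite{Lo2}, Laza and O'Grady \cite{LO1} proposed to study $\cF_{2d}$ through the models $\Proj R(\cF_{2d},\lambda+\beta\Delta)$, where $\Delta$ is a Heegner divisor. The guiding principle of their Hassett--Keel--Looijenga program is that the variation of these models is arithmetic: \emph{the loci which get flipped or contracted are strict transforms of Shimura subvarieties.} In degree $2$ this goes back to Shah and Looijenga \cite{Sh,Lo2}. In degree $4$ the centers were predicted in \cite{LO1}. The prediction was proved in \cite{LO2} for hyperelliptic quartics, and by Ascher, DeVleming and Liu \cite{ADL} for all quartics. Greer, Laza, Li, Si and Tian have extended the conjectural picture to higher degrees; see the account in \cite{CWY}. In the present paper we show that the principle fails in every degree greater than $4$, with the possible exception of degree $8$.

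In arbitrary degree no boundary divisor is singled out by GIT. There is, however, a variation of models which involves no choice, namely the one leading from $\lambda$ to the canonical class:
\[
L_w:=K_{\cF_{2d}}+(w-19)\lambda,\qquad \cF_{2d}(w):=\Proj R(\cF_{2d},L_w),\qquad w\in\QQ,\ w>19 .
\]
These rings are finitely generated (Proposition~\ref{models}). By Borcherds' relations they are of the kind considered in \cite{LO1}. For quartics, for example, $L_w=(w-54)\lambda+\frac{13}{2}H_h+\frac{77}{2}H_u$, where $H_h$ and $H_u$ are the hyperelliptic and unigonal divisors.

Write $\Bs(L)\subset\cF_{2d}$ for the stable base locus of a class $L$. We call an irreducible subvariety $Y$ a \emph{center}, with \emph{critical value} $w_0$, if $Y\not\subset\Bs(L_{w_0})$ and $Y$ is an irreducible component of $\Bs(L_w)$ for all $w<w_0$ close to $w_0$. Centers for $\lambda+\beta\Delta$ are defined in the same way, with $\beta$ increasing.

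\begin{thmA}
Let $d\notin\{1,2,4\}$. The variation of models $\cF_{2d}(w)$ has a center $Y$, of codimension at least $3$, which is not a Shimura subvariety. Let $w_0$ be its critical value. On a minimal model for $L_{w_0}$, the strict transform of $Y$ is an irreducible component of the exceptional locus of the contraction onto $\cF_{2d}(w_0)$, and it is mapped to a point. The number of such centers tends to infinity with $d$.
\end{thmA}

The phenomenon is not special to the canonical direction. Theorem~\ref{boundary} establishes it for a large class of boundary divisors; here is the first case. For $j=1,2,3$, let $H_j\subset\cF_6$ be the divisor of surfaces $(S,h)$ with a primitive isotropic class of degree $j$. These are the unigonal, hyperelliptic and trigonal divisors.

\begin{thmB}
Let $\Delta=a_1H_1+a_2H_2+a_3H_3$, with all $a_j$ positive and rational. Let $Y\subset\cF_6$ be the closure of the locus of elliptic $K3$ surfaces with a section $\sigma$ and a fiber $f=C_0+C_1$ of Kodaira type $III$, where $\sigma\cdot C_1=0$, quasi-polarized by $2\sigma+4f-C_1$. Then $Y$ is a center for $\lambda+\beta\Delta$. It has dimension $16$, while its very general member has Picard number $3$.
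\end{thmB}

The reason is the following. The three exceptional centers of \cite{LO1} are attached to the singularities $E_{12},E_{13},E_{14}$, and they parametrize elliptic surfaces with a fiber of type $II^*,III^*,IV^*$. These fibers are detected by the Picard lattice. Arnold's series continues with $E_{18}$ and $E_{19}$, which correspond to fibers of type $IV$ and $III$, and the Picard lattice does not distinguish these from $I_3$ and $I_2$. Thus $Y$ is a divisor, but not a Heegner divisor, in a Shimura subvariety $Z$. Looijenga's count of hyperplanes predicts that $Z$ is flipped at $w_0$. We show that $Y$ is flipped there, while $Z$ is not.

The main difficulty is to prove that $Z$ is not flipped, because this requires sections on the whole moduli space. We obtain them from a general criterion (Theorem~\ref{survive}), proved by making $Z$ a log canonical center on a minimal model and applying adjunction.

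Several ingredients have earlier sources. That a stratum can survive because its own boundary is big was discovered in \cite{LO1}; there the cause is Gritsenko's relation, which involves only Heegner divisors. Poincar\'e series with poles along an arrangement were used by Looijenga \cite{Lo2}, and subadjunction was applied to stable base loci by Takayama \cite{Ta}. Our families of surfaces are deformations of negative weight in the sense of Pinkham \cite{Pi}; compare \cite{Lo1} for the triangle singularities and \cite{EP} for the bimodal ones.

\subsection*{Structure of the paper}
In Section~\ref{s1} we discuss Borcherds' relation in arbitrary degree and construct the models. Section~\ref{s2} contains the criterion for a stratum to survive. In Section~\ref{s3} we study three period spaces attached to bimodal singularities. In Section~\ref{s4} we map them to $\cF_{2d}$ and prove Theorems A and B.

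\subsection*{Open questions}
We do not decide the case of degree $8$ (see Remark~\ref{eight}), and we do not list all the centers in any degree. We expect, but do not prove, that the flips replace our centers by loci of surfaces with a singular point of type $E_{18}$, $E_{19}$ or $W_{17}$.

\section{Arrangements and log canonical models}\label{s1}

\subsection{Set up}
Root lattices are negative definite, and a \emph{root} is a vector of square $-2$. For a negative definite lattice $M$, we let $r(M)$ be half the number of its roots. Coefficients and parameters are rational, and $\sim$ denotes $\QQ$-linear equivalence.

Let $T$ be an even lattice of signature $(2,n)$, with Type IV domain $\cD_T$ and stable orthogonal group $\wt O^+(T)$. A \emph{hyperplane} is a subset $v^\perp\cap\cD_T$ with $v\in T_\QQ$ and $v^2<0$. A point of $\cD_T$ is \emph{$T$-generic} if it lies on no hyperplane of $\cD_T$. A \emph{form of weight $j$} is an $\wt O^+(T)$-invariant meromorphic function on the affine cone over $\cD_T$, homogeneous of degree $-j$. If $n\geq3$, the Baily--Borel boundary has codimension at least $2$, so forms are rational sections of $j\lambda$.

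Fix $d\geq2$, and put
\[
\Lambda=\Lambda_{2d}:=\II_{2,18}\oplus\langle-2d\rangle,\qquad
\cD:=\cD_\Lambda,\qquad \Gamma:=\wt O^+(\Lambda),\qquad \cF=\cF_{2d}:=\Gamma\backslash\cD .
\]
Let $\cF^*$ be the Baily--Borel compactification. An \emph{arrangement} is a $\Gamma$-invariant sum $\Delta=\sum a_HH$ of hyperplanes of $\cD$, involving finitely many orbits. We set $\mult_x\Delta:=\sum_{H\ni x}a_H$, and we identify $\Delta$ with the $\QQ$-divisor on $\cF$ whose pull-back it is. For $m$ sufficiently divisible, the sections of $m(s\lambda+\Delta)$ are the forms of weight $ms$ with divisor at least $-m\Delta$. Let $\cR$ be the sum of the \emph{mirrors}, i.e.\ of the hyperplanes along which $\cD\to\cF$ ramifies. On $\cF$ it is half the branch divisor, and
\[
L_w\sim w\lambda-\cR .
\]

\subsection{Borcherds' relation in arbitrary degree}
Let $T\subset\II_{2,26}$ be primitive of signature $(2,n)$, with orthogonal complement $M$. By \cite{BKPS}, the quasi-pullback $\Phi_T$ of Borcherds' form $\Phi_{12}$ is holomorphic, has weight $12+r(M)$, and transforms under $\wt O^+(T)$ by the determinant. Its divisor is $\sum\delta^\perp\cap\cD_T$, summed over the pairs of roots $\pm\delta$ of $\II_{2,26}$ not in $M$.

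The lattice $\Lambda$ embeds primitively in $\II_{2,26}$, because $E_8$ represents $-2d$ primitively. Choose any primitive embedding, let $\Omega$ be the orthogonal complement, and put $\cA:=\dv\Phi_\Lambda-\cR$. Then
\begin{equation}\label{borcherds}
L_w\sim\bigl(w-12-r(\Omega)\bigr)\lambda+\cA .
\end{equation}

We will use the following fact: \emph{in an irreducible root system, the roots lying outside a given proper subspace span the whole space.} Indeed their span is stable under the Weyl group.

\begin{lemma}\label{support}
The arrangement $\cA$ is effective. Its hyperplanes are the non-empty sets $\delta^\perp\cap\cD$, where $\delta$ is a root of $\II_{2,26}$ lying neither in $\Lambda$ nor in $\Omega$.
\end{lemma}

\begin{proof}
A pair of roots of $\Lambda$ defines a mirror and contributes $1$ to its multiplicity in $\dv\Phi_\Lambda$. So it suffices to show that every other mirror has multiplicity at least $2$. By \cite[\S3]{GHS}, the corank one sublattice of $\Lambda$ defined by such a mirror is unimodular, or $2$-elementary of determinant $4$. Its orthogonal complement $\Omega'\subset\II_{2,26}$ has rank $8$, hence it is $E_8$, $D_8$ or $E_7\oplus A_1$. The multiplicity is $r(\Omega')-r(\Omega)$. Since $\Omega\subset\Omega'$ is primitive of rank $7$ and is not $E_7$, the fact above shows that this number is at least $7$.
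\end{proof}

\subsection{Existence of the models}
The next result is an application of known theorems on log canonical pairs.

\begin{proposition}\label{models}
Let $w_0>19$. The ring $R(\cF,L_{w_0})$ is finitely generated. If $\Bs(L_{w_0})\neq\cF$, there are a normal projective variety $X$ birational to $\cF$, an effective divisor $B$ and a $\QQ$-Cartier class $\lambda_X$ on $X$ with the following properties. Put $L^X_w:=K_X+B+(w-19)\lambda_X$.
\begin{enumerate}
\item $\cF\setminus\Bs(L_{w_0})$ is an open subset of $X\setminus B$, on which $\lambda_X=\lambda$.
\item $L^X_{w_0}$ is semiample.
\item Sections of multiples of $\lambda$ and of $L_w$ extend to sections of the same multiples of $\lambda_X$ and of $L^X_w$. For $w$ close to $w_0$, all sections of multiples of $L^X_w$ arise in this way.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\ov\cF$ be a projective toroidal compactification which is a finite quotient of one with normal crossing boundary, and let $\partial$ be its reduced boundary. Then $\ov\cF$ is $\QQ$-factorial, $(\ov\cF,\partial+\cR)$ is log canonical, and $K_{\ov\cF}+\partial+\cR\sim19\lambda$. By Koecher's principle, $w\lambda-\cR$ has the same ring of sections on $\cF$ and on $\ov\cF$.

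By \cite[Theorem 1.1]{Bi}, if a log canonical pair has $\QQ$-linearly trivial log canonical class over a base, then subtracting an effective $\QQ$-Cartier part of its boundary gives a pair with a good minimal model or a Mori fiber space over that base. Hence $(\ov\cF,\partial)$ has a log canonical model $(X_1,B_1)$ over $\cF^*$. It contains $\cF$, and it has the same rings of sections. For small $\epsilon>0$, the class
\[
A:=\epsilon(K_{X_1}+B_1)+(1+\epsilon)(w_0-19)\lambda
\]
is ample, and $K_{X_1}+B_1+A=(1+\epsilon)(K_{X_1}+B_1+(w_0-19)\lambda)$.

By \cite[Theorems 1.5 and 1.7]{HH}, a projective log canonical pair whose boundary contains an ample divisor has a minimal model program ending with a Mori fiber space or with a semiample log canonical class. This gives finite generation. Under our hypothesis the second case occurs. Let $X$ be the result, and let $B,\lambda_X$ be the push-forwards of $B_1,\lambda$. Each step contracts an extremal ray, so it preserves $\QQ$-Cartier classes, and it is an isomorphism outside the stable base locus. This proves (1), (2) and the first part of (3). The discrepancies of the finitely many contracted divisors increase strictly for $w=w_0$, hence also for nearby $w$. This proves the second part.
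\end{proof}

We call $X$ a \emph{minimal model for $L_{w_0}$}, and we denote by $\phi\colon X\to\cF_{2d}(w_0)$ the contraction defined by $L^X_{w_0}$.

\begin{remark}\label{iso}
Suppose that $\phi$ is an isomorphism near a point $x\in\cF\setminus\Bs(L_{w_0})$. Then $x\notin\Bs(L_w)$ for $w$ close to $w_0$. Indeed, fix $m>0$ with $m\lambda_X$ Cartier. A high twist of $\phi_*\mathscr O_X(-m\lambda_X)$ is globally generated, so $jL^X_{w_0}-m\lambda_X$ has a section not vanishing at $x$, for $j$ large and divisible. Now apply Item (3).
\end{remark}

\section{Strata and their critical values}\label{s2}

\subsection{First order critical values}
The first order prediction of \cite{LO1} is that a point $x$ enters the base locus of $s\lambda+\Delta$ when $s$ drops below $\mult_x\Delta$. We show that it never enters earlier, and we produce sections with controlled vanishing just below that value.

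\begin{proposition}\label{poincare}
Let $\Delta$ be an effective arrangement, let $x\in\cD$, and put $\mu:=\mult_x\Delta$.
\begin{enumerate}
\item The image of $x$ does not belong to $\Bs(\mu\lambda+\Delta)$.
\item Suppose that $\mu>0$, and let $W$ be the intersection of the hyperplanes of $\Delta$ through $x$. Let $\epsilon>0$ be small, and let $m$ be large and divisible. Then $|m((\mu-\epsilon)\lambda+\Delta)|$ contains a finite-dimensional linear system with the following property. On the blow-up of $\cD$ along $W$, over a neighborhood of $x$, it is the sum of a free system and $m\epsilon$ times the exceptional divisor.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $\mu>0$. Let $v_1^\perp,\dots,v_l^\perp$ be the hyperplanes of $\Delta$ through $x$, with $v_i\in\Lambda$ primitive. Let $a_i$ be their coefficients, and put $\ell_i:=(v_i,\cdot)$. Let $\Gamma_1<\Gamma$ be the stabilizer of the set $\{\pm v_i\}$, and let $\Gamma_0<\Gamma_1$ be the subgroup, of finite index, fixing each $v_i$. Take $0\le\epsilon\leq\frac12\min a_i$, and take $m$ such that $m\epsilon$ and all the $ma_i$ are even integers. For a $\Gamma_1$-invariant homogeneous polynomial $Q$ of degree $m\epsilon$ in the $\ell_i$, put
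\[
P_Q:=\sum_{\gamma\in\Gamma/\Gamma_0}\gamma\Bigl(Q\prod_i\ell_i^{-ma_i}\Bigr).
\]

This is a linear combination of series $\sum_\gamma\prod_i(\gamma v_i,z)^{-n_i}$ with $ma_i/2\leq n_i\leq ma_i$. Fix a Euclidean norm on $\Lambda_{\mathbb R}$, and let $z$ vary in a compact subset of the cone over $\cD$. There is $c>0$ such that $|(v,z)|\geq c\|v\|$ for all but finitely many $v\in\Lambda$ of a given square. The tuples $(\gamma v_i)_i$ are distinct, so each series is dominated by $\prod_i\sum_{v^2=v_i^2}|(v,z)|^{-n_i}$. It therefore converges as soon as all $n_i>21$. Every term has poles bounded by $m\Delta$, hence $P_Q$ is a section of $m((\mu-\epsilon)\lambda+\Delta)$.

A local equation of this section at $x$ is $P_Q\prod\ell_i^{ma_i}$. The cosets in $\Gamma_1/\Gamma_0$ contribute $[\Gamma_1:\Gamma_0]\,Q$. For any other $\gamma$, some $v_j$ is missing from $\{\pm\gamma v_i\}$, and the contribution of $\gamma$ is divisible by $\ell_j^{ma_j}$. Thus
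\[
P_Q\prod_i\ell_i^{ma_i}\equiv[\Gamma_1:\Gamma_0]\,Q\pmod{I_W^{m\epsilon+1}} .
\]
Taking $\epsilon=0$ and $Q=1$ gives (1). For (2), note that a basis of the span of the $\ell_i$ gives normal coordinates to $W$. The invariants of a finite group in a sufficiently divisible degree have no common zero except the origin, so the $P_Q$ span the required system.
\end{proof}

\subsection{Strata which are not flipped}
Let $\cD_T\subset\cD$ be a positive-dimensional intersection of hyperplanes of $\cA$, with $T\subsetneq\Lambda$ primitive. Let $Z\subset\cF$ be its image, and let $M:=T^\perp\subset\II_{2,26}$. Let $\nu$ be the number of mirrors containing $\cD_T$, and put
\[
n:=\dim Z,\qquad w_M:=12+r(M),\qquad w_0:=w_M-\nu .
\]
If $x$ is $T$-generic, then $\mult_x\cA=r(M)-r(\Omega)-\nu$. Hence \eqref{borcherds} reads
\begin{equation}\label{threshold}
L_{w_0-\epsilon}\sim(\mult_x\cA-\epsilon)\lambda+\cA .
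\end{equation}
By Proposition~\ref{poincare}, no $T$-generic point maps to $\Bs(L_{w_0})$. Assume that $w_0>19$, and let $\phi\colon X\to\cF_{2d}(w_0)$ be as above. We regard $T$-generic points as points of both $\cF$ and $X$, and we let $V\subset X$ be the strict transform of $Z$.

\begin{theorem}\label{survive}
Let $w$ be close enough to $w_0$.
\begin{enumerate}
\item Near a $T$-generic point, $\Bs(L_w)\subset Z$ and $\Exc(\phi)\subset V$.
\item Let $\wt Z$ be a resolution of the closure of $Z$ in $\cF^*$. If $K_{\wt Z}+(w_M-n)\lambda$ is big, then $Z\not\subset\Bs(L_w)$ and $V\not\subset\Exc(\phi)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $P:=L^X_{w_0}$. By \eqref{threshold}, Proposition~\ref{poincare}(2) at a $T$-generic point $x$ gives a linear system $\mathfrak d\subset|mL_{w_0-\epsilon}|$. We extend it to a subsystem of $|m(P-\epsilon\lambda_X)|$.

(1) Near $x$, the base locus of $\mathfrak d$ is contained in $Z$. This proves the first inclusion. Let $C\subset X$ be an irreducible curve through a point $x'\notin V$ close to $x$. Then $(P-\epsilon\lambda_X)\cdot C\geq0$. Moreover $\lambda_X\cdot C>0$, because some hyperplane section of $\cF^*$ contains $x'$ but not $C$. Hence $P\cdot C>0$, and $\phi$ is an isomorphism at $x'$ by Zariski's Main Theorem.

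(2) Put $c:=19-n$ and $\theta:=(c+\nu)/\epsilon$. We may assume that $m>\theta$. Let $\Theta$ be $\theta/m$ times a general member of $\mathfrak d$, so that
\begin{equation}\label{theta}
\Theta\sim\theta P-(c+\nu)\lambda_X .
\end{equation}
Near $x$, the pull-back of $K_X+B+\Theta$ to $\cD$ is $K_\cD-\cR+\Theta$. Blow up $\cD_T$. The exceptional divisor has log discrepancy $c+\nu-\theta\epsilon=0$. By Bertini, the strict transform of $\Theta$ has smooth support transverse to it, and its coefficient is less than $1$. The mirrors have negative coefficients. Log canonicity and log canonical centers are preserved by crepant finite quotients. Thus $(X,B+\Theta)$ is log canonical at the generic point of $V$, and $V$ is a log canonical center.

We apply adjunction in the form given by \cite[Theorems 1.1 and 1.2]{FH}, which requires log canonicity only at the generic point of the center. On the normalization $V'$ of $V$ it gives
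\[
(K_X+B+\Theta)|_{V'}=K_{V'}+B'+J,
\]
where $B'$ is effective, and $J$ is the push-forward of a nef divisor from a projective birational model. Since $w_0-19+c+\nu=w_M-n$, Equation~\eqref{theta} yields
\begin{equation}\label{adj}
(1+\theta)P|_{V'}\sim K_{V'}+(w_M-n)\lambda_X|_{V'}+B'+J .
\end{equation}

Our hypothesis does not depend on the resolution. So we may assume that there is a birational morphism $g\colon\wt Z\to V'$, and that $J$ comes from a nef divisor on $\wt Z$. Represent $\lambda$ by a rational multiple of a general hyperplane section of $\cF^*$. Its pull-back to $\wt Z$ has no component outside a prescribed dense open set. The corresponding divisor $\lambda_X|_{V'}$ is effective and agrees with it on such a set. Hence $\lambda_X|_{V'}\geq g_*\lambda$. It follows that the right-hand side of \eqref{adj} is the sum of an effective divisor and the push-forward of a big one.

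Thus $P|_V$ is big, and no curve in $V$ through a very general point $x$ of $V$ is contracted by $\phi$. By (1), no other curve through $x$ is contracted. So $\phi$ is an isomorphism at $x$, and we conclude by Remark~\ref{iso}.
\end{proof}

\section{Period spaces attached to three bimodal singularities}\label{s3}

\subsection{Set up, and statement of the result}
Let $M=E\oplus A_k$ be one of the lattices in the table below. Its determinant is square-free, so every embedding $M\subset\II_{2,26}$ is primitive. The embedding is unique up to isometry by \cite[Theorem 1.14.4]{Ni}. Let $T:=M^\perp$, of signature $(2,n)$, and let $q_T$ be its discriminant form.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|c|c|l|c}
M&n&|\det T|&w_M&\text{values of }q_T\text{ modulo }2&\text{singularity}\\ \hline
E_8\oplus A_1&17&2&133&0,\ \frac12&E_{19}\\
E_8\oplus A_2&16&3&135&0,\ \frac23&E_{18}\\
E_7\oplus A_4&15&10&85&0,\ \frac3{10},\ \frac7{10},\ \frac45,\ \frac65,\ \frac32&W_{17}
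\end{array}
\]
The only isometries of $q_T$ are $\pm1$. Hence $O^+(T)$ and $\wt O^+(T)$ have the same quotient $\cF_T$. Let $\cS\subset\cD_T$ be the union of the hyperplanes $\delta^\perp$, where $\delta$ is a root of $\II_{2,26}$ lying neither in $M$ nor in $T$. Put $\cD_T^\circ:=\cD_T\setminus\cS$, and let $\cF_T^\circ$ be its image in $\cF_T$.

\begin{theorem}\label{bimodal}
There is a prime divisor $Y_T\subset\cF_T$ with the following properties.
\begin{enumerate}
\item Let $\Psi$ be a form of weight $j$, holomorphic on $\cD_T^\circ$. If $j<0$, then $\Psi$ vanishes on $Y_T$. If $j=0$, then $\Psi$ is constant on $Y_T$.
\item A very general point of $Y_T$ is $T$-generic.
\end{enumerate}
Moreover:
\begin{enumerate}
\item[(3)] The class $K+(w_M-n)\lambda$ is big on every resolution of $\cF_T^*$.
\end{enumerate}
\end{theorem}

The proof takes up the rest of the section.

\subsection{A form of negative weight}
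The lattice $E^\perp$ is $\II_{2,18}$ or $\Lambda_2$. We recall the standard consequences of the Torelli theorem and of the surjectivity of the period map. The period space of $\II_{2,18}$ parametrizes Weierstrass $K3$ surfaces with $ADE$ singularities. The complement of the unigonal divisor in $\cF_2$ parametrizes double planes with $ADE$ singularities, and the unigonal divisor is the locus where $E_7$ extends to $E_8$. In both cases, the singular points of the surface with period $z$ correspond to the irreducible components of the root system of $z^\perp\cap E^\perp$.

Now $z\in\cD_T$ lies in $\cD_T^\circ$ if and only if $E$ and $A_k$ are irreducible components of the root system of $z^\perp\cap\II_{2,26}$. Hence $\cF_T^\circ$ parametrizes pairs $(S,p)$, where $S$ is a surface as above and $p\in S$ is an $A_k$ point. A point of the affine cone corresponds to the further choice of a $2$-form $\omega$. We present the triple $(S,p,\omega)$ as
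\[
y^2=F(x,s),\qquad p=(0,0,0),\qquad \omega=\frac{dx\wedge ds}{y}.
\]
If $k\le2$, then $F=x^3+b_2(s)x^2+b_4(s)x+b_6(s)$ with $\deg b_i\leq2i$. If $k=4$, then $F$ is an affine equation of a sextic whose tangent line at $p$ is $s=0$. Presentations can be chosen locally holomorphically in the period. Define $\varphi(F)$ as follows.
\begin{itemize}
\item If $k=1$, let $cx^2+c'xs+c''s^2$ be the quadratic part of $F$, and put $\varphi:=c^3/(c'^2-4cc'')$.
\item If $k=2$, let $(cx+c's)^2$ and $C(x,s)$ be the quadratic and cubic parts of $F$, and put $\varphi:=c^{12}/C(-c',c)^2$.
\item If $k=4$, then $F=c(s-\kappa x^2)^2$ plus terms $x^is^j$ with $i+2j\geq5$. Write $F(x,\kappa x^2)=gx^5+O(x^6)$, and put $\varphi:=c\kappa^4/g^2$.
\end{itemize}
The denominators are non-zero because $p$ is exactly of type $A_k$.

\begin{lemma}\label{negative}
The function $\varphi$ is a non-zero form, holomorphic on $\cD_T^\circ$. Its weight is $-2,-6,-2$ for $k=1,2,4$ respectively.
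\end{lemma}

\begin{proof}
Two presentations of $(S,p)$ differ by a unipotent change and a scaling. The unipotent changes are generated by $x\mapsto x+u(s)$ with $u(0)=0$, and by projective transformations (of the base, or of the plane) tangent to the identity at the origin. They preserve $\omega$, multiply $F$ by a unit with value $1$ at $p$, and have differential $(x,s)\mapsto(x+as,s)$. So they preserve the numerator and the denominator of $\varphi$. For $k=4$, note that $F=gx^5+O(x^6)$ along every arc $s=\kappa x^2+O(x^3)$, and that these arcs are preserved.

A scaling replaces $F$ by $uF(\alpha x,\beta s)$, where $u\alpha^3=1$ if $k\leq2$. It multiplies $\omega^2$ by $\chi^{-1}$, where
\begin{equation}\label{chi}
\chi:=u\alpha^2\beta^2 .
\end{equation}
It multiplies $\varphi$ by $u\alpha^4\beta^{-2}=\chi^{-1}$, by $u\alpha^6\beta^{-6}=\chi^{-3}$, and by $\chi^{-1}$ respectively. This gives the weights. Finally, $\varphi\neq0$ for a general $F$.
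\end{proof}

\subsection{The zero divisor}
Let $Y_T$ be the closure of $\{\varphi=0\}\subset\cF_T^\circ$. For $k=1,2$, the equation $\varphi=0$ says that the fiber through $p$ is of type $III$, $IV$ respectively. For $k=4$, it says that $\kappa=0$. After completing the cube (for $k\le2$) and scaling, these surfaces are given by $F=F_0+\sum t_{ij}x^is^j$, with the following data. The last column will be used below.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|l|c}
k&F_0&(a,b;e)&\text{monomials }x^is^j&G_0\\ \hline
1&x^3+xs&(1,2;3)&xs^2,\dots,xs^8,\ s^2,\dots,s^{12}&\xi^3+\xi\eta^7\\
2&x^3+s^2&(2,3;6)&xs^2,\dots,xs^8,\ s^3,\dots,s^{12}&\xi^3+\eta^{10}\\
4&x^5+s^2&(2,5;10)&i+j\leq6,\ 2i+5j>10&\xi^5\eta+\eta^4
\end{array}
\]
If $x,s$ are given weights $a,b$, then $F_0$ has weight $e$, and the other monomials have larger weight. So $p$ is an $A_k$ point for every value of $t=(t_{ij})$. Let $\mathbb A$ be the affine space of parameters, and let $\mathbb U\subset\mathbb A$ be the open set where the surface $S_t$ has only $ADE$ singularities.

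The point $p$ is the only singular point of $S_t$ on the curve $s=0$. For $k=4$ this holds because the line $s=0$ meets the sextic transversally at one further point. Remove this curve and, if $k\leq2$, the zero section, which lies in the smooth locus. What remains is an affine surface
\[
S_t^\circ:\quad y^2=G_t(\xi,\eta).
\]
Here $\eta=1/s$, while $\xi=x/s^4$ if $k\leq2$ and $\xi=x/s$ if $k=4$. The polynomial $G_0$ is quasi-homogeneous, and it defines the singularity $E_{19}$, $E_{18}$ or $W_{17}$. The difference $G_t-G_0$ consists of monomials of lower weight. Among them are $1,\xi,\eta$, with arbitrary coefficients.

\begin{lemma}\label{codim}
The complement of $\mathbb U$ in $\mathbb A$ has codimension at least $2$.
\end{lemma}

\begin{proof}
Consider the projection which forgets the constant term of $G_t$. It has finite fibers on $\mathbb A\setminus\mathbb U$, because a polynomial has finitely many critical values. The image of $\mathbb A\setminus\mathbb U$ consists of polynomials with a degenerate critical point. It is not dense, because adding a general linear function makes all critical points non-degenerate.
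\end{proof}

In particular $\mathbb U$ is non-empty and irreducible. It maps onto $\{\varphi=0\}$, so $Y_T$ is a prime divisor.

\begin{proof}[Proof of Theorem~\ref{bimodal}(1)]
After squaring, we may assume that $j$ is even. Evaluating $\Psi$ at the period of $(S_t,p,\omega)$ gives a holomorphic function $\psi$ on $\mathbb U$. By Lemma~\ref{codim}, it extends to $\mathbb A$. The group $\CC^*$ acts on $\mathbb A$ with positive weights, by $F\mapsto\tau^{-e}F(\tau^ax,\tau^bs)$. By \eqref{chi},
\[
\psi(\tau\cdot t)=\tau^{(2a+2b-e)j/2}\,\psi(t).
\]
The number $2a+2b-e$ equals $3$ or $4$. Letting $\tau$ tend to $0$ gives both assertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bimodal}(2)]
Suppose that $S_t^\circ$ is smooth, and let $\wt S_t$ be the minimal resolution of $S_t$. The curves in $\wt S_t\setminus S_t^\circ$ span the orthogonal complement of $T_\QQ$ in $H^2(\wt S_t,\QQ)$. Hence $H_2(S_t^\circ,\QQ)$ maps onto $T_\QQ$.

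Since $G_t-G_0$ has lower weight, $S_t^\circ$ is a Milnor fiber of $y^2=G_0$. The family contains a Morsification, obtained by adding linear and constant terms, so its monodromy group contains the reflections in all vanishing cycles. These cycles span $H_2(S_t^\circ,\QQ)$ and form a single orbit up to sign \cite[\S\S2--3]{AGV}. An invariant subspace of $T_\QQ$ therefore contains all of them, or is orthogonal to all of them. As $T$ is non-degenerate, the monodromy representation on $T_\QQ$ is irreducible. For very general $t$, the algebraic classes in $T_\QQ$ form a proper invariant subspace, which must be zero.
\end{proof}

\subsection{The canonical class}
By \cite[Theorem 2.1]{GHS} and \cite[Appendix A]{Ma}, for $n\geq9$ the quotient $O^+(T)\backslash\cD_T$ has a projective toroidal compactification $\ov\cF_T$ with canonical singularities and with no branch divisor in the boundary $\partial$. Let $\cR_T$ be the sum of the mirrors of $O^+(T)$. Then
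\begin{equation}\label{can}
K_{\ov\cF_T}+(w_M-n)\lambda\sim C:=\dv\Phi_T-\cR_T-\partial ,
\end{equation}
where the divisor of $\Phi_T$ is taken on $\ov\cF_T$.

\begin{lemma}\label{order}
The divisor $C$ is effective, and its support is $\ov\cF_T\setminus\cF_T^\circ$.
\end{lemma}

\begin{proof}
Let $v\in T$ be a primitive vector defining a mirror, and let $l$ be its divisibility. Then $v^2\in\{-l,-2l\}$, so $q_T(v/l)$ is $-1/l$ or $-2/l$. The list of values of $q_T$ shows that $v$ is a root. Hence, on $\cD_T$, the divisor $\dv\Phi_T-\cR_T$ is effective with support $\cS$.

It remains to prove that $\Phi_T$ vanishes to order at least $2$ along every boundary divisor. We use the following fact: \emph{an even negative definite lattice of rank $13\leq r\leq16$, with determinant at most $10$ in absolute value, contains a root.} Indeed, Blichfeldt's bound $\frac2\pi\Gamma(2+\frac r2)^{2/r}$ for Hermite's constant is less than $3.2$ in this range, and $3.2\cdot10^{1/13}<4$.

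Since $q_T$ is anisotropic, each $0$-dimensional cusp comes from a splitting $T=U\oplus T_1$, and its lattice of translations is $T_1$. There is a Fourier expansion $\Phi_T=\sum c(\ell)q^\ell$, where $\ell\in T_1^\vee$ lies in the closed positive cone. Every boundary divisor corresponds, at some such cusp, to a primitive $\rho\in T_1$ in that cone. The order of $\Phi_T$ along it is the minimum of $(\ell,\rho)$ over the $\ell$ with $c(\ell)\neq0$. The form $\Phi_T$ is odd under reflections in roots of $T_1$, so $c(\ell)=0$ whenever $\ell$ is orthogonal to such a root. Suppose that $(\ell,\rho)\in\{0,1\}$. We will find a root orthogonal to $\ell$.

If $\rho^2=0$, then $T_1=U\oplus T_0$ with $\rho\in U$, and $T_0$ contains a root $\delta$ by the fact above. Either $\ell\in\QQ\rho$ or $(\ell,\rho)=1$. In both cases the root $\delta-(\ell,\delta)\rho$ is orthogonal to $\ell$. The same argument treats all $\ell$ with $\ell^2=0$.

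In the remaining case $\rho^2\geq2$, $\ell^2>0$ and $(\ell,\rho)=1$. Then $\ell$ is primitive in $T_1^\vee$, and $\ell^2\leq1/\rho^2\le 1/2$. The negative definite lattice $\ell^\perp\cap T_1$ has rank $n-1$, and its determinant has absolute value $\ell^2|\det T|\leq5$. So it contains a root.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bimodal}(3)]
By Lemmas~\ref{negative} and~\ref{order}, the poles of $\varphi$ on $\ov\cF_T$ lie in the support of $C$. Thus $C+\epsilon\dv\varphi$ is effective for small $\epsilon>0$. Since $\dv\varphi$ is equivalent to a negative multiple of the big class $\lambda$, the divisor $C$ is big. By \eqref{can}, and because $\ov\cF_T$ has canonical singularities, $K+(w_M-n)\lambda$ is big on one resolution, and hence on all of them.
\end{proof}

\section{Centers which are not Shimura subvarieties}\label{s4}

\subsection{Statement of the main results}
Let $M=E\oplus A_k$ and $T$ be as in Section~\ref{s3}.

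\begin{definition}
A primitive sublattice $\Omega\subset M$ is \emph{admissible in degree $2d$} if its orthogonal complement in $\II_{2,26}$ is isometric to $\Lambda_{2d}$, and $\Omega\not\subset E$.
\end{definition}

Given such an $\Omega$, we identify $\Lambda$ with $\Omega^\perp$. Then $T\subset\Lambda$, and there is a finite map $\cF_T\to\cF_{2d}$. It is birational onto its image $Z$, because an element of $\Gamma$ carrying one $T$-generic point to another preserves $T$. Let $Y\subset Z$ be the image of $Y_T$, and let $x\in\cD_T$ be $T$-generic.

\begin{theorem}\label{main}
Let $\Omega$ be admissible. Then $Y$ is a center for $L_w$, with critical value $w_0=w_M-\mult_x\cR\geq61$. Its strict transform on a minimal model for $L_{w_0}$ is an irreducible component of $\Exc(\phi)$, and $\phi$ maps it to a point. The smallest Shimura subvariety containing $Y$ is $Z\neq Y$.
\end{theorem}

We say that an arrangement is \emph{short} if each of its hyperplanes is orthogonal to a vector $v\in\Lambda^\vee$ with $-2<v^2<0$. By Lemma~\ref{support}, $\cA$ is short.

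\begin{theorem}\label{boundary}
Let $\Omega$ be admissible, with $k\leq2$. Let $\Delta$ be an effective short arrangement such that $K_\cF$ is equivalent to a multiple of $\lambda$ on the complement of $\Delta$. Suppose that $\Delta$ contains $Z$; this is automatic if $\Delta$ is not big. Then $Y$ is a center for $\lambda+\beta\Delta$, with critical value $1/\mult_x\Delta$.
\end{theorem}

Here \emph{big} means that $\Delta-\epsilon\lambda$ is $\QQ$-effective for some $\epsilon>0$. Suppose that, as for quartics, the complement of a short $\Delta$ agrees in codimension $1$ with a normal projective variety whose class group has rank $1$. Then the hypothesis on $K_\cF$ holds, and $\Delta$ is not big.

\begin{proposition}\label{exist}
The lattice $E_8\oplus A_2$ has an admissible sublattice in degree $2d$ for every $d\notin\{1,2,4,10\}$, and the number of distinct subvarieties $Z$ obtained in this way tends to infinity with $d$. The lattice $E_7\oplus A_4$ has an admissible sublattice in degree $20$, and $E_8\oplus A_1$ has one in degree $6$.
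\end{proposition}

Theorem A follows at once from Theorem~\ref{main} and Proposition~\ref{exist}. We will deduce Theorem B at the end of the section.

\subsection{The base loci}

\begin{lemma}\label{restrict}
Let $\Delta$ be an arrangement, not necessarily effective. Suppose that $\Delta=\cA$, or that $k\le2$ and $\Delta$ is short. Then $Y\subset\Bs(s\lambda+\Delta)$ for $s<\mult_x\Delta$. For $s=\mult_x\Delta$, any two sections of $m(s\lambda+\Delta)$ are linearly dependent on $Y$.
\end{lemma}

\begin{proof}
We claim that a hyperplane of $\Delta$ which meets $\cD_T^\circ$ contains $\cD_T$. For $\cA$, this follows from Lemma~\ref{support} and the definition of $\cS$. In the second case, take $v\in\Lambda^\vee$ with $-2<v^2<0$, and suppose that $v^\perp$ meets $\cD_T$ without containing it. The projection $u\in T^\vee$ of $v$ satisfies $v^2\leq u^2<0$. Hence $u^2=-\frac32$ if $k=1$, and $u^2=-\frac43$ if $k=2$. The class in $M^\vee/M$ glued to $u$ contains a vector $u'$ of square $-\frac12$, respectively $-\frac23$. Then $u+u'$ is a root of $\II_{2,26}$, and so $v^\perp\cap\cD_T\subset\cS$. This proves the claim.

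Let $\ell_i$ be linear equations of the hyperplanes of $\Delta$ containing $\cD_T$, and let $a_i$ be their coefficients. The group $\wt O^+(T)<\Gamma$ fixes the $\ell_i$. If $\Psi$ is a section of $m(s\lambda+\Delta)$, the restriction of $\Psi\prod\ell_i^{ma_i}$ to $\cD_T$ is therefore a form, of weight $m(s-\mult_x\Delta)$. By the claim, it is holomorphic on $\cD_T^\circ$, and it is a local equation of the restricted section there. Now apply Theorem~\ref{bimodal}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The lattice $\Omega$ is not orthogonal to $A_k$, by admissibility. It is not orthogonal to $E$, because it has rank $7$. Hence $M_\QQ$ is spanned by the roots of $M$ which are not orthogonal to $\Omega$. By Lemma~\ref{support}, each of these lies in $\Omega$ or defines a hyperplane of $\cA$. Thus $\cD_T$ is an intersection of hyperplanes of $\cA$. The mirrors containing it belong to a Weyl group of rank at most $19-n\leq4$, so there are at most $24$ of them, and $w_0\geq85-24$. By Theorem~\ref{bimodal}(3), both parts of Theorem~\ref{survive} apply.

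By Theorem~\ref{bimodal}(2), we may choose the $T$-generic point $x$ over $Y$. Then $Y\not\subset\Bs(L_{w_0})$, by \eqref{threshold} and Proposition~\ref{poincare}(1). Let $w<w_0$ be close to $w_0$. Lemma~\ref{restrict} gives $Y\subset\Bs(L_w)$. By Theorem~\ref{survive}, a component of $\Bs(L_w)$ containing $Y$ is contained in $Z$ and is different from $Z$. As $Y$ is a divisor in $Z$, this component is $Y$.

By Remark~\ref{iso}, the strict transform of $Y$ lies in $\Exc(\phi)$, and the same argument shows that it is a component. By the last assertion of Lemma~\ref{restrict}, it is mapped to a point.

Lastly, a very general surface parametrized by $Y$ has transcendental lattice $T$. Hodge structures on $T$ whose endomorphism field is larger than $\QQ$ form countably many families of dimension at most $n/2$, whereas $\dim Y=n-1$. So the endomorphism field is $\QQ$, and the Hodge group is $SO(T_\QQ)$ by \cite{Za}. Therefore $Z$ is the smallest Shimura subvariety containing $Y$.
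\end{proof}

\begin{proof}[Proof of Theorem~\ref{boundary}]
By hypothesis $L_{w_0}\sim s\lambda+\Delta_1$, with $\Delta_1$ supported on $\Delta$. By \eqref{threshold}, the class $(s-\mult_x\cA)\lambda+\Delta_1-\cA$ is trivial. Neither it nor its negative has stable base points, so Lemma~\ref{restrict} gives $s=\mult_x\Delta_1$. If $\Delta$ does not contain $Z$, then $s=0$. In that case $\Delta_1\sim L_{w_0}$ is big, and so is $\Delta$.

Now suppose that $\mu:=\mult_x\Delta>0$, and choose $x$ over $Y$. Take $e>0$ so large that $\Delta_2:=e\Delta-\Delta_1$ is effective. Then
\[
e\bigl((\mu-\epsilon)\lambda+\Delta\bigr)\sim L_{w_0-e\epsilon}+\bigl((\mult_x\Delta_2)\lambda+\Delta_2\bigr).
\]
By Proposition~\ref{poincare}(1), $x$ is not a stable base point of the last summand, nor of $\mu\lambda+\Delta$. For small $\epsilon>0$, the locus $\Bs((\mu-\epsilon)\lambda+\Delta)$ is therefore contained in $\Bs(L_{w_0-e\epsilon})$ near $x$. It contains $Y$ by Lemma~\ref{restrict}. By Theorem~\ref{main}, $Y$ is one of its components.
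\end{proof}

\subsection{Admissible lattices}

\begin{proof}[Proof of Proposition~\ref{exist}]
The diagrams $E_6\oplus A_1$ and $A_3\oplus A_4$ are subdiagrams of $E_8$, with orthogonal complements $\langle-6\rangle$ and $\langle-20\rangle$. By \cite[Theorem 1.14.4]{Ni}, every primitive embedding of these lattices in $\II_{2,26}$ has complement $\Lambda_6$, respectively $\Lambda_{20}$. So the inclusions of diagrams
\[
E_6\oplus A_1\subset E_8\oplus A_1,\qquad A_3\oplus A_4\subset E_7\oplus A_4,
\]
taken summand by summand, are admissible in degrees $6$ and $20$.

Now let $\Pi:=U\oplus A_2$, embedded primitively in $\II_{3,19}$. Let $h\in\Pi$ be primitive of square $2d$. Put $\Lambda:=h^\perp$ and $T:=\Pi^\perp$, and embed $\Lambda$ primitively in $\II_{2,26}$, with complement $\Omega$. The complement $M$ of $T$ in $\II_{2,26}$ has rank $10$ and the discriminant form of $A_2$. It glues with $E_6$ to an even unimodular lattice of rank $16$, which must be $E_8^2$ because it contains $E_6$. Thus $M\cong E_8\oplus A_2$.

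If $\Omega\subset E_8$, then $T\subset E_8^\perp\subset\Lambda$. The complement of the unimodular lattice $E_8^\perp$ in $\II_{3,19}$ is then a copy of $U$ in $\Pi$ containing $h$. So $\Omega$ is admissible unless $h$ is orthogonal to a direct summand $A_2$ of $\Pi$.

The lattice $\Pi$ has a basis of roots $\sigma,C_0,C_1,C_2$, in which the $C_i$ form a triangle and $\sigma$ is joined to $C_0$. Deleting any vertex leaves a finite or affine diagram. Hence these roots bound a simplex of finite volume, and they are the simple roots of a Weyl chamber. The only primitive isotropic vector in the closed chamber is $f:=C_0+C_1+C_2$. Consider
\[
h=a(\sigma+f)+bf-iC_1-jC_2,\qquad d=ab-(i^2-ij+j^2).
\]
This vector lies in the closed chamber if and only if
\begin{equation}\label{alcove}
2i\geq j,\qquad 2j\geq i,\qquad i+j\leq a\leq b .
\end{equation}
Assume \eqref{alcove}. A summand $A_2$ orthogonal to $h$ is an irreducible component of the root system of $h^\perp\cap\Pi$, so it is spanned by two adjacent simple roots. Unless these are $C_1,C_2$, a third simple root is joined to exactly one of them, which is impossible for a direct summand. Thus every primitive $h$ satisfying \eqref{alcove} with $(i,j)\neq(0,0)$ gives an admissible lattice. We use the following choices.
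\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|l|l}
a&(i,j)&\text{values of }d\text{ covered}\\ \hline
2&(1,1)&d\geq3\text{ odd}\\
3&(1,1),(2,1)&d\geq6,\ d\not\equiv1\pmod 3\\
4&(2,2)&d=16\\
5&(1,1),(2,1),(2,2),(3,2)&d\geq21,\ 5\nmid d\\
7&(1,1),(2,1),(2,2),(3,2),(3,3),(4,2),(4,3)&d=40\text{ and }d\geq48
\end{array}
\]
Together they cover every $d\notin\{1,2,4,10\}$.

Finally, let $a\leq\sqrt d$ be a prime not dividing $3d$. The congruence $i^2-ij+j^2\equiv-d\pmod a$ has a solution. Using the affine Weyl group $W(A_2)\ltimes aA_2$, we may assume that $2i\geq j$, $2j\geq i$ and $i+j\leq a$. Then $b\geq d/a\geq a$, and we obtain an admissible lattice. The subvariety $Z$ determines the pair $(\Pi,h)$ up to isometry, hence it determines $a=h\cdot f$. The number of such primes tends to infinity with $d$.
\end{proof}

\begin{proof}[Proof of Theorem B]
The vectors $v\in\Lambda_6^\vee$ with $-2<v^2<0$ have square $-j^2/6$, with $j\in\{1,2,3\}$. By Eichler's criterion, they define exactly the divisors $H_1,H_2,H_3$. Hence $\Delta$ is short, and its support contains that of $\cA$. By \eqref{borcherds}, Theorem~\ref{boundary} applies to $E_6\oplus A_1\subset E_8\oplus A_1$.

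It remains to identify the center. Its very general member is an elliptic surface with a fiber of type $III$ and Picard lattice $U\oplus A_1$. The nef classes of square $6$ in this lattice are $\sigma+4f$ and $2\sigma+4f-C_1$. The polarization has orthogonal complement $E_6^\perp\cap E_8=A_2$, so it is the second one.
\end{proof}

\begin{remark}\label{eight}
For $d=1,2,4$, the lattice $\Omega$ is $E_7$, $D_7$, $A_7$ respectively. An irreducible root lattice in $M$ lies in one summand, so no admissible lattice exists. This agrees with the known results in degrees $2$ and $4$, and it is the reason why our method says nothing in degree $8$.
\end{remark}

\end{document}
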